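\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\bar}{\overline}
\numberwithin{equation}{section}

\newtheoremstyle{colon}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}{\noindent{\bf Proof:}\ }{\hfill$\blacksquare$\par\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Complex manifolds as hypersurfaces\\[3mm] in Oka manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

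\begin{abstract}
A complex manifold is called Oka if holomorphic maps to it from convex
sets can be approximated by entire maps. A closed embedding is called
acyclic if it is a homotopy equivalence. We solve the problem of acyclic
embedding into Oka manifolds for all complex manifolds, compact or not,
K\"ahler or not. In dimension $n\geq 2$ the codimension is the least
possible: every complex $n$-manifold $X$ is a regular fibre of a
holomorphic function on an Oka manifold $Y$ of dimension $n+1$, and a
deformation retract of $Y$. If $X$ is K\"ahler, so is $Y$. We also show
that every proper subvariety of a complex manifold of dimension at least
$3$ has a neighbourhood which is biholomorphic to an open subset of an
Oka manifold. The manifolds we construct are covered by copies of the
basin of one holomorphic contraction.
\end{abstract}

{\small\noindent{\bf Keywords:} Oka manifold, acyclic embedding,
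holomorphic contraction, Fatou--Bieberbach domain, analytic disc.

\noindent{\bf 2020 Mathematics Subject Classification:} 32Q56, 32Q40, 32H50.}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Embedding theorems are usually available only for complex manifolds
with many functions, or with many sections of line bundles. Remmert's
theorem puts a Stein manifold into $\C^N$, and Kodaira's theorem puts a
Hodge manifold into $\C P^N$. Both targets are Oka manifolds, that is,
holomorphic maps to them from Stein manifolds obey the homotopy
principle (\cite{Gr}, \cite{F}). It is natural to ask which manifolds
embed into some Oka manifold, and whether this can be done without
changing the homotopy type.

The second question comes from the holomorphic homotopy theory of
L\'arusson (\cite{L}, \cite[\S 7]{FL}). He placed the complex manifolds
in a model category, in such a way that a manifold is fibrant exactly
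when it is Oka, and a holomorphic map is a weak equivalence exactly when
it is a homotopy equivalence. Every manifold has a fibrant model, but a
priori this model is only a simplicial presheaf. An acyclic embedding
into an Oka manifold is a fibrant model which is again a manifold.

L\'arusson asked for acyclic embeddings of Stein manifolds into targets
which are elliptic in Gromov's sense, a condition stronger than Oka.
Ritter constructed them for open Riemann surfaces (\cite{Ri}). Recently
Guo, Kusakabe and Wang realized prescribed homotopy types by Oka
manifolds, glued from copies of an affine space of large dimension
(\cite{GKW}). Combined with the Oka principle and Remmert's theorem,
this gives acyclic embeddings of Stein manifolds into Oka manifolds, of
large codimension. That deduction needs a Stein source. A general
compact complex manifold has no non-constant meromorphic functions, and
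the Oka principle says nothing about maps from it.

In this paper we treat Oka targets and arbitrary sources. We prove that
every complex manifold of dimension at least $2$ embeds acyclically into
an Oka manifold as a \emph{hypersurface} (Theorem \ref{main}). Hence
every complex manifold has a fibrant model which is a manifold
(Corollary \ref{fibrant}). If acyclicity is dropped, one can also
prescribe a whole neighbourhood of the embedded variety, which may then
be singular (Theorem \ref{germ}). We make no claim about elliptic targets.

The argument runs as follows. Let $\Delta$ be the unit disc. We attach
pieces of $\C^{n+1}$ to $X\times\Delta$ along open subsets of its
boundary, called windows. A holomorphic disc with boundary in a window
can be approximately continued to an entire curve, and the basin of a
contraction fits along this curve. Three requirements compete. The
windows must be disjoint, or the result is not Hausdorff. The discs they
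bound must nevertheless fill $X\times\Delta$. Finally, the attached
pieces must add no topology. Windows built from thin totally real bands
meet all three.

\subsection{Basic definitions}

All manifolds are Hausdorff and second countable.

\begin{definition}
A complex manifold $Y$ is an {\bf Oka manifold} if, for all $m$, every
holomorphic map to $Y$ from a neighbourhood of a compact convex set
$K\subset\C^m$ is a uniform limit on $K$ of holomorphic maps $\C^m\to Y$.
\end{definition}

\begin{definition}
A complex manifold $Y$ of dimension $N$ is {\bf strongly dominable} if
for each $y\in Y$ there is a holomorphic map $\C^N\to Y$ which sends $0$
to $y$ and is locally biholomorphic at $0$.
\end{definition}

We use one result which is not classical. It is due to An, Du, Guo, Wang
and Xie.

\begin{theorem}[\cite{ADGWX}]\label{criterion}
A complex manifold is Oka if and only if it is strongly dominable.
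\end{theorem}

In particular, a manifold covered by open subsets biholomorphic to
$\C^N$ is Oka. The construction of such coverings below does not depend
on Theorem \ref{criterion}.

We write $S^1=\partial\Delta$. Points of $\C^n\times\C$ are denoted by
$(z,w)$, and $\|z\|=\max_k|z_k|$. For $c\in\Delta$ we put
\[
\mu_c(w)=\frac{w+c}{1+\bar c w}.
\]
This is an automorphism of $\Delta$, holomorphic near $\bar\Delta$, with
inverse $\mu_{-c}$.

\section{Holomorphic contractions and gluing}

\subsection{The basin of a contraction along a disc}

It is well known that copies of $\C^{n+1}$ can be confined to narrow
regions (\cite{DE}, \cite{RR}, \cite{Gl}). We obtain the one we need
from a shift-like map of the kind studied in \cite{BP}.

\begin{claim}\label{basin}
For every $n\geq1$ there is a domain ${\cal B}\subset\C^n\times\C$,
biholomorphic to $\C^{n+1}$, such that
\[
0\in{\cal B}\subset\{\|z\|<\max(1,|w|)\}.
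\]
\end{claim}

\begin{pf}
Consider the polynomial automorphism
\[
\gamma(z_1,\dots,z_n;\,w)=\Bigl(z_2,\dots,z_n,\ \frac w2+2z_1^2;\ z_1\Bigr).
\]
Its differential $\Lambda$ at $0$ satisfies
$\Lambda^{n+1}=\frac12\operatorname{Id}$. Thus $\Lambda$ is
diagonalizable, and its eigenvalues have the same modulus, less than
$1$. There are no resonances, so by Poincar\'e's theorem there is a germ
of a biholomorphism $\phi$ with $\phi\gamma=\Lambda\phi$. The formula
$\phi=\Lambda^{-k}\phi\gamma^k$ extends $\phi$ to a biholomorphism from
the basin of attraction $\cal B$ of $0$ onto $\C^{n+1}$.

Suppose that $m:=\|z\|\geq\max(1,|w|)$, and let $(z',w')=\gamma(z,w)$.
Then $|w'|\leq m$. Also $\|z'\|\geq m$: this is clear if $|z_k|=m$ for
some $k\geq2$, and if $|z_1|=m$, then $|z'_n|\geq 2m^2-m/2\geq m$. So the
closed set $\{\|z\|\geq\max(1,|w|)\}$ is mapped into itself. It does not
contain $0$, hence it does not meet $\cal B$.
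\end{pf}

\begin{proposition}\label{disc}
Let $G\subset\C^n\times\C$ be an open set containing $\{|w|>1\}$. Let $f$
be a holomorphic map from a neighbourhood of $\bar\Delta$ to $\C^n$, with
$(f(w),w)\in G$ for all $w\in\bar\Delta$. Suppose that a point
$(z_0,w_0)\in G$ satisfies one of the following conditions:
\begin{enumerate}
\item[(i)] $|w_0|\leq1$ and $z_0=f(w_0)$;
\item[(ii)] $|w_0|>1$;
\item[(iii)] $|w_0|=1$, and $z_0$, $f(w_0)$ lie in the same component of
the slice $\{z:(z,w_0)\in G\}$.
\end{enumerate}
Then $(z_0,w_0)$ lies in an open subset of $G$ biholomorphic to $\C^{n+1}$.
\end{proposition}

\begin{pf}
In cases (i) and (ii) there is a polynomial map $p:\C\to\C^n$, as close
to $f$ on $\bar\Delta$ as we wish, with $p(w_0)=z_0$. Indeed, let $p_0$ be
a Taylor polynomial of $f$ of high degree. In case (i) add to it the small
constant $z_0-p_0(w_0)$. In case (ii) add $(z_0-p_0(w_0))(w/w_0)^k$ with
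$k$ large. We may thus assume that the graph of $p$ over $\bar\Delta$ lies
in $G$.

The automorphism
\[
\Phi(z,w)=\bigl(p(w+w_0)+\epsilon z,\ w+w_0\bigr),\qquad\epsilon>0,
\]
sends $0$ to $(z_0,w_0)$. Let $(z,w)\in\cal B$. If $|w+w_0|>1$, then
$\Phi(z,w)\in G$. Otherwise $\|z\|<1+|w_0|$ by Claim \ref{basin}, so
$\Phi(z,w)$ is within $\epsilon(1+|w_0|)$ of the graph of $p$ over
$\bar\Delta$. This graph is compact. Hence $\Phi({\cal B})\subset G$ for
small $\epsilon$.

We reduce (iii) to (i). Join $f(w_0)$ to $z_0$ in the slice by a path
$\sigma:[0,1]\to\C^n$. By the Weierstrass theorem we may take $\sigma$
polynomial. Let $E$ be the interior of an ellipse, with $0\in E$ and
$1\in\partial E$, lying in a small neighbourhood of $[0,1]$. Let
$\psi:\Delta\to E$ be the conformal map with $\psi(0)=0$ and $\psi(1)=1$.
It extends holomorphically across $S^1$. Put
\[
\psi_k(w)=\psi\Bigl(\Bigl(\frac{1+w/w_0}{2}\Bigr)^k\Bigr),\qquad
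f_k=f+\sigma\circ\psi_k-\sigma(0).
\]
Then $f_k(w_0)=z_0$. Choose $E$ so that the compact set
$\sigma(\bar E)\times\{w_0\}$ lies in $G$. Since $f(w_0)=\sigma(0)$, we
have $(f_k(w),w)\in G$ for all $w\in\bar\Delta$ in a neighbourhood of $w_0$
which does not depend on $k$. On the rest of $\bar\Delta$, the maps $f_k$
converge to $f$ uniformly. So for large $k$ case (i) applies to $f_k$.
\end{pf}

\subsection{Gluing along windows}

Let $M$ be a complex manifold of dimension $n+1$.

\begin{definition}
A {\bf box} in $M$ is a chart $(z,w)$, together with a bounded convex
domain $B\subset\C^n$, such that the image of the chart contains
$\bar B\times\bar\Delta$. We regard $P=B\times\Delta$ and its closure both
as subsets of $\C^{n+1}$ and as subsets of $M$. A {\bf window} of this box
is a relatively open subset $W\subset B\times S^1$.
\end{definition}

\begin{definition}\label{admissible}
Let $O\subset M$ be open. A finite or countable family of boxes $P_i$ with
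windows $W_i$ is {\bf admissible} for $O$ if:
\begin{enumerate}
\item The windows are pairwise disjoint in $M$, and disjoint from $O$.
\item Each point of $W_i$ has a neighbourhood whose intersection with
$P_i$ lies in $O$.
\end{enumerate}
\end{definition}

For an admissible family we put $O_i=O\cap P_i$ and, in the coordinates of
the $i$-th box,
\begin{equation}\label{Gi}
G_i=O_i\cup W_i\cup\{|w|>1\}\subset\C^n\times\C.
\end{equation}
This set is open by condition (2). Its part $\{|w|>1\}$ is \emph{not}
identified with anything in $M$. Let $\hat O$ be the space obtained by
gluing each $G_i$ to $O$ along $O_i$.

\begin{proposition}\label{glue}
The space $\hat O$ is a complex manifold, containing $O$ and all the $G_i$
as open subsets. If $M$ has a K\"ahler form, its restriction to $O$ extends
to a K\"ahler form on $\hat O$.
\end{proposition}

\begin{pf}
We glue countably many manifolds along open sets by biholomorphisms, so
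only the Hausdorff property needs a proof. Suppose that two distinct points
$y,y'$ cannot be separated. They do not lie in a common piece. We may
assume that $y\in G_i$, and that $y'$ lies in $O$ or in some $G_j$,
$j\neq i$. Different pieces meet only inside $O$. Hence there is a sequence
in $O_i$ converging to both $y$ and $y'$.

On this sequence $|w|<1$, so $y\in O_i\cup W_i$, and the sequence converges
to $y$ in $M$ as well. In the same way, $y'$ lies in $O$ or in $W_j$, and
is the limit of the sequence in $M$. Thus $y$ and $y'$ give the same point
of $M$. By condition (1), this point belongs neither to $W_i$ nor to $W_j$.
So it lies in $O$, and $y=y'$, a contradiction.

Let $\omega$ be a K\"ahler form on $M$. On a convex neighbourhood $\Omega$
of $\bar P_i$ in $\C^{n+1}$, write $\omega=dd^c u$. Since $\bar P_i$ is
compact and convex, there is a smooth strictly plurisubharmonic exhaustion
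$\rho$ of $\C^{n+1}$ with $\bar P_i\subset\{\rho<0\}$ and
$\{\rho\leq0\}\subset\Omega$. Let $\chi$ be a cut-off function with compact
support in $\Omega$, equal to $1$ near $\{\rho\leq0\}$. Let $\kappa$ be a
smooth convex function on $\R$ which vanishes on $(-\infty,0]$ and has
positive derivative on $(0,\infty)$. For large $C$, the function
$u_i=\chi u+C\kappa(\rho)$ is strictly plurisubharmonic on $\C^{n+1}$ and
equals $u$ on $P_i$. The forms $dd^cu_i$ on $G_i$ and $\omega$ on $O$ agree
on the overlaps.
\end{pf}

\section{Embeddings into Oka manifolds}

\subsection{Discs attached to totally real bands}

In this subsection $n\geq2$.

\begin{definition}
The {\bf standard band} is the following subset of the unit torus in $\C^n$:
\[
A=\bigl\{(e^{\sqrt{-1}\theta},e^{\sqrt{-1}(\theta+t_2)},\dots,
e^{\sqrt{-1}(\theta+t_n)}):\ \theta\in\R,\ t_2^2+\dots+t_n^2\leq1\bigr\}.
\]
\end{definition}

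It is the product of a circle and a closed $(n-1)$-ball, and $z_1$ is the
projection to the circle. Although $A$ has only half the real dimension of
$\C^n$, the discs it bounds fill an open set. This remains true after
finitely many points are removed from it.

\begin{claim}\label{banddiscs}
There is $r\in(0,1)$, depending only on $n$, with the following property.
For each finite set $Q\subset A$ there is a compact set
$L\subset A\setminus Q$ such that, for every $a\in\C^n$ with $\|a\|\leq r$,
some map $d:\bar\Delta\to\bar\Delta^n$, holomorphic near $\bar\Delta$,
satisfies
\[
d_1(\zeta)=\zeta,\qquad d(a_1)=a,\qquad d(S^1)\subset L.
\]
\end{claim}

\begin{pf}
For $a\in\Delta^n$ and $0\leq s\leq 1/n$, define $d=d^{a,s}$ by
\[
d_1(\zeta)=\zeta,\qquad
d_k(\zeta)=\mu_{a_k}\bigl(e^{\sqrt{-1}s}\mu_{-a_1}(\zeta)\bigr),\quad k\geq2.
\]
Then $d(a_1)=a$, and $d(S^1)$ lies in the unit torus. For $a=0$ it is the
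circle $t_2=\dots=t_n=s$, which is in the interior of $A$. By compactness,
there is $r$ such that $d^{a,s}(S^1)\subset A$ for all $s$ and all
$\|a\|\leq r$.

Fix $a$. If $q\in d^{a,s}(S^1)$, then $d_2^{a,s}(q_1)=q_2$, and this holds
for at most one $s$. Hence $d^{a,s}(S^1)$ avoids $Q$ for some $s$. The same
$s$ works for all parameters in a compact neighbourhood of $a$ in
$\{\|a\|\leq r\}$. Finitely many such neighbourhoods cover this polydisc,
and we let $L$ be the union of the corresponding circles.
\end{pf}

Two bands in different charts of a manifold meet, in general, in finitely
many points. Claim \ref{banddiscs} allows us to remove these intersections
by finger moves without losing the discs.

\begin{proposition}\label{bands}
Let $X$ be a complex manifold of dimension $n\geq2$. There are at most
countably many charts $z=z^{(i)}$ on $X$, and for each $i$ a bounded convex
domain $B_i\supset\bar\Delta^n$ with closure in the image of the chart, an
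open set $V_i\subset B_i$, and a map $\vartheta_i:V_i\to S^1$, such that:
\begin{enumerate}
\item The sets $V_i$ are pairwise disjoint in $X$.
\item Each $V_i$ is diffeomorphic to the product of $S^1$ and a convex
domain, with $\vartheta_i$ corresponding to the projection to $S^1$.
\item Each point of $X$ has, for some $i$, coordinates $a\in\Delta^n$ in the
$i$-th chart, and there is a map $d:\bar\Delta\to\bar\Delta^n$, holomorphic
near $\bar\Delta$, with
\[
d(a_1)=a,\qquad d(S^1)\subset V_i,\qquad
\vartheta_i(d(\zeta))=\zeta\ \text{ for }\zeta\in S^1.
\]
\end{enumerate}
\end{proposition}

\begin{pf}
{\bf Step 1: the charts.}
Cover $X$ by coordinate balls whose charts extend to neighbourhoods of their
closures. Take a star refinement $\cal U$ of this cover: for each
$U\in\cal U$, one of the balls, say $B(U)$, contains all members of $\cal U$
which meet $U$. For $x\in X$, choose $U\ni x$. Translate and rescale the
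coordinates on $B(U)$ so that $x$ is the origin and $\{\|z\|\leq2\}$ is a
subset of $U$, as small as we please. Using an exhaustion of $X$, select
charts of this kind, indexed by integers $i$, for which the polydiscs
$\{\|z\|\leq2\}$ form a locally finite family, and the polydiscs
$\{\|z\|<r/2\}$ cover $X$. Let $B_i$ be the corresponding balls, and let
$A_i\subset X$ be the standard band of the $i$-th chart.

We now change the charts one after another by small generic translations.
The polydiscs $\{\|z\|<r\}$ still cover $X$. Since $\dim A_i=n$ and
$\dim_\R X=2n$, Sard's theorem lets us arrange that any two bands meet
transversally, in finitely many points interior to both, and that no three
bands meet. The family $\{A_i\}$ is locally finite, and
\begin{equation}\label{star}
A_i\cap A_j\neq\emptyset\quad\Longrightarrow\quad A_i\subset B_j.
\end{equation}
Let $Q_i$ be the finite set of double points on $A_i$, and let
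$L_i\subset A_i\setminus Q_i$ be given by Claim \ref{banddiscs}.

{\bf Step 2: removing the double points.}
For each double point $q\in A_i\cap A_j$, $i<j$, choose a smooth embedded
arc $\alpha_q\subset A_i$ from $\partial A_i$ to $q$, meeting $\partial A_i$
transversally and only at its initial point. Since $A_i$ is connected of
dimension at least $2$, we can take these arcs pairwise disjoint, with $q$
the only double point on $\alpha_q$. Then $\alpha_q\cap A_j=\{q\}$, so
$\alpha_q$ avoids $L_j$. By \eqref{star}, $\alpha_q\subset B_j$. Choose a
locally finite family of pairwise disjoint neighbourhoods $N_q$ of the arcs,
such that $N_q\subset B_j\setminus L_j$, the only bands meeting $N_q$ are
$A_i$ and $A_j$, and the only double point in $N_q$ is $q$.

There is a diffeomorphism $h_q$ of $X$, with compact support in $N_q$, such
that
\begin{equation}\label{finger}
h_q(A_i)\subset A_i\setminus\{q\}.
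\end{equation}
To see this, prolong $\alpha_q$ slightly beyond $\partial A_i$, inside the
unit torus of the $i$-th chart. Take a vector field with compact support in
$N_q$ which is tangent to this torus, has the prolonged arc as an integral
curve, and nowhere points out of $A_i$ along $\partial A_i$. Its flow maps
$A_i$ into itself for positive times. At some positive time it carries a
point outside $A_i$ to $q$, and this gives $h_q$.

Let $H_j$ be the composition of the $h_q$ over all $q\in A_i\cap A_j$ with
$i<j$, and put $A_j'=H_j^{-1}(A_j)$. Then $H_j$ is the identity on $L_j$, and
$L_j\subset A'_j\subset B_j$. The compact sets $A'_j$ form a locally finite
family, and we claim that they are pairwise disjoint. Outside the sets $N_q$
the bands have not changed, and they have no double points there. Inside
$N_q$, where $q\in A_i\cap A_j$ and $i<j$, only the $j$-th band has changed,
and \eqref{finger} gives
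\[
A'_i\cap A'_j\cap N_q=h_q^{-1}\bigl(h_q(A_i)\cap A_j\cap N_q\bigr)=\emptyset.
\]

{\bf Step 3: thickening.}
Let $A^\epsilon$ be the neighbourhood of $A$ formed by the points with
coordinates $z_k=\rho_ke^{\sqrt{-1}(\theta+t_k)}$, where $t_1=0$,
$\sum t_k^2<1+\epsilon$ and $|\rho_k-1|<\epsilon$. For small $\epsilon$ it is
the product of a circle and a convex domain, with projection $z_1/|z_1|$ to
the circle. Put
\[
V_j=H_j^{-1}(A_j^{\epsilon_j}),\qquad\vartheta_j=\frac{z_1}{|z_1|}\circ H_j.
\]
For small $\epsilon_j$ these sets are pairwise disjoint, and
$V_j\subset B_j$. This gives (1) and (2). Since $\vartheta_j=z_1$ on $L_j$,
property (3) follows from Claim \ref{banddiscs}.
\end{pf}

To lift these discs to $X\times\Delta$, we use the following fact.

\begin{claim}\label{moebius}
For all $w_0,b\in\Delta$ there is $c\in\Delta$ with $\mu_c(w_0)=b$. Moreover,
$\mu_c(w)\neq-w$ for all $c\in\Delta$ and $w\in S^1$.
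\end{claim}

\begin{pf}
The equation $w_0+c=b(1+\bar cw_0)$ is $\R$-linear in $c$, and has a solution
because $|bw_0|<1$. If $1+\bar cw_0$ vanished, we would get $c=-w_0$ and
$|w_0|=1$. Hence
\[
0<|1+\bar cw_0|^2-|w_0+c|^2=(1-|c|^2)(1-|w_0|^2),
\]
and $|c|<1$. For $w\in S^1$ we have $\mu_c(w)/w=v/\bar v$, where
$v=1+c\bar w$ has positive real part. So this quotient is not $-1$.
\end{pf}

\subsection{Acyclic embeddings of codimension one}

\begin{theorem}\label{main}
Let $X$ be a connected complex manifold of dimension $n\geq2$. Then there are
a connected complex manifold $Y$ of dimension $n+1$ and a holomorphic
submersion $w:Y\to\C$ with the following properties.
\begin{enumerate}
\item The set $w^{-1}(\Delta)$ is biholomorphic to $X\times\Delta$ over
$\Delta$. In particular, $X=w^{-1}(0)$ is a closed hypersurface in $Y$.
\item The manifold $Y$ is covered by open subsets biholomorphic to
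$\C^{n+1}$, and is therefore an Oka manifold.
\item The hypersurface $X$ is a deformation retract of $Y$.
\item Every K\"ahler form on $X$ extends to a K\"ahler form on $Y$.
\end{enumerate}
\end{theorem}

\begin{pf}
Let $M=X\times\C$ and $O=X\times\Delta$. With the data of Proposition
\ref{bands}, take the boxes $P_i=B_i\times\Delta$ and the windows
\[
W_i=\{(x,w)\in V_i\times S^1:\ w\neq-\vartheta_i(x)\}.
\]
This family is admissible, because the $V_i$ are pairwise disjoint and
$P_i\subset O$. Put $Y=\hat O$. The coordinate $w$ is a well defined
submersion on $Y$, and $w^{-1}(\Delta)=O$. This proves (1). Statement (4)
follows from Proposition \ref{glue}, applied to a product metric on
$X\times\C$.

Let us prove (2). Take $(x,w_0)\in O$, and let $i$, $a$, $d$ be given for $x$
by Proposition \ref{bands} (3). By Claim \ref{moebius}, there is $c$ with
$\mu_c(w_0)=a_1$. The map $f=d\circ\mu_c$ satisfies $f(w_0)=a$, and its graph
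over $\Delta$ lies in $P_i$. For $w\in S^1$ we have $f(w)\in V_i$ and
\[
\vartheta_i(f(w))=\mu_c(w)\neq-w,
\]
so that $(f(w),w)\in W_i$. Thus the graph of $f$ over $\bar\Delta$ lies in
$G_i$. By Proposition \ref{disc} (i), the point $(x,w_0)$ lies in a copy of
$\C^{n+1}$.

Every $G_i$ contains a graph of this kind, because the proof of Proposition
\ref{bands} provides discs $d$ in every chart. The points of $G_i$ with
$|w|>1$ are therefore covered by Proposition \ref{disc} (ii). If $|w_0|=1$,
the slice of $G_i$ over $w_0$ is $\vartheta_i^{-1}(S^1\setminus\{-w_0\})$,
which is connected. So the points of $W_i$ are covered by Proposition
\ref{disc} (iii). We have now dealt with all points of $Y$, and Theorem
\ref{criterion} applies.

It remains to prove (3). Consider the collars
\[
C_i=\{(x,tw):\ (x,w)\in W_i,\ 1/2<t<2\}\subset G_i
\]
and the open sets $E_i=C_i\cup\{|w|>1\}\subset G_i$. The sets $E_i$ are
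pairwise disjoint in $Y$, since $E_i\cap O\subset V_i\times\Delta$. Put
\[
Y'=O\cup\bigcup_i C_i,\qquad Y''=\bigcup_i E_i.
\]
These open sets cover $Y$, and $Y'\cap Y''=\bigcup_i C_i$.

The window $W_i$ is a bundle of open intervals over $V_i$, with section
$x\mapsto(x,\vartheta_i(x))$, and $\vartheta_i$ is a homotopy equivalence.
Hence $w/|w|:C_i\to S^1$ is a homotopy equivalence. So is $w/|w|:E_i\to S^1$,
because multiplication of $w$ by $t\in[1,2]$ preserves $E_i$ and its subset
$\C^n\times\{|w|>1\}$, and deforms the first into the second. It follows that
$Y'\cap Y''\hookrightarrow Y''$ is a homotopy equivalence. The manifold $Y$
is the homotopy pushout of $Y'$ and $Y''$ over their intersection, so
$Y'\hookrightarrow Y$ is a homotopy equivalence too.

Finally, $Y'$ is an open subset of $X\times\C$ with star-shaped fibres over
$X$, and it deformation retracts to $X\times\{0\}$. Thus the inclusion of the
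closed submanifold $X$ in $Y$ is a homotopy equivalence, and $X$ is a
deformation retract. In particular, $Y$ is connected.
\end{pf}

\begin{corollary}\label{fibrant}
Every connected complex manifold admits an acyclic closed holomorphic
embedding into an Oka manifold. In particular, it has a fibrant model in
L\'arusson's model structure which is a complex manifold.
\end{corollary}

\begin{pf}
A point is Oka. If $X$ is a Riemann surface, apply Theorem \ref{main} to
$X\times\C$. In all other cases apply it to $X$.
\end{pf}

\begin{remark}
The codimension in Theorem \ref{main} cannot be lowered unless $X$ is already
Oka. For Riemann surfaces our argument gives only codimension $2$, because
the finger moves need bands of dimension at least $2$.
\end{remark}

\subsection{Embeddings with a prescribed neighbourhood}

In Theorem \ref{main}, a neighbourhood of $X$ is a product. We now show that
an arbitrary neighbourhood can occur. This time the windows are slits cut in
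the interior of the given manifold, and the discs attached to one window have
to avoid all the others.

\begin{theorem}\label{germ}
Let $M$ be a complex manifold of dimension $N\geq3$, and let $K\subset M$ be
a closed connected set of zero $(2N-1)$-dimensional Hausdorff measure. For
instance, $K$ may be a nowhere dense complex subvariety, or a real
submanifold of codimension at least $2$. Then some neighbourhood of $K$ in
$M$ is biholomorphic to an open subset of a connected Oka manifold $Y$, in
which $K$ is closed. The manifold $Y$ is covered by open subsets
biholomorphic to $\C^N$, and it is K\"ahler if $M$ is.
\end{theorem}

\begin{pf}
Write $N=n+1$, so that $n\geq2$.

{\bf Step 1: the boxes.}
Take coordinates centred at a point of $K$. The natural map
$\C^N\setminus0\to\C P^{N-1}\times\R^{>0}$ is smooth, its target has real
dimension $2N-1$, and its fibres are the circles about $0$ in complex lines.
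The image of $K\setminus 0$ has measure zero, so arbitrarily small such
circles avoid $K$. After a linear change of coordinates, we get an
arbitrarily small box $\{\|z\|<2,\ |w|<1\}$, centred at the given point, with
\[
K\cap\{\|z\|\leq2,\ |w|=1\}=\emptyset.
\]
Choose a locally finite family of such boxes $P_i$ for which the sets
$\{\|z\|<1/4,\ |w|<1/4\}$ cover $K$. Let $T_i$ be the unit torus
$|z_1|=\dots=|z_n|=|w|=1$ of the $i$-th chart. It has real dimension $N$.
After small generic translations of the charts, any two of these tori meet in
a finite set. The family is still locally finite, the tori still avoid $K$,
and the compact sets $K_i=K\cap\{\|z\|\leq1/2,\ |w|\leq1/2\}$ cover $K$.

{\bf Step 2: the discs.}
Fix $i$ and a point $(a,b)\in K_i$. For $g=(g_1,\dots,g_n)\in\Aut(\Delta)^n$,
define $f=f^{a,b,g}$ by
\[
f_k(w)=\mu_{a_k}\bigl(\zeta\,g_k(\zeta)\bigr),\qquad\zeta=\mu_{-b}(w).
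\]
This map is holomorphic near $\bar\Delta$, and $f(b)=a$. Its graph over
$\Delta$ lies in $\Delta^{n+1}$, and its graph over $S^1$ lies in $T_i$.

The group $\Aut(\Delta)$ is transitive on $\Delta$ and on $S^1$. Therefore the
evaluation $(g,w)\mapsto(f(w),w)$ gives two submersions
\[
\Aut(\Delta)^n\times(\Delta\setminus\{b\})\to\Delta^{n+1},\qquad
\Aut(\Delta)^n\times S^1\to T_i.
\]
For $j\neq i$, the set $T_j$ meets each of the two targets in a submanifold of
real codimension $n+1\geq3$, possibly empty. Its preimages have dimension less
than that of $\Aut(\Delta)^n$, so their projections to $\Aut(\Delta)^n$ have
measure zero. The point $(a,b)$ lies on no torus, because it belongs to $K$.
Hence, for almost all $g$, the graph of $f$ over $\bar\Delta$ avoids the closed
set $\bigcup_{j\neq i}T_j$.

The same $g$ works for all points in a compact neighbourhood of $(a,b)$ in
$K_i$. Cover $K_i$ by finitely many such neighbourhoods, and let $S_i$ be the
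union of the corresponding graphs over $\bar\Delta$. The set
$S_i\subset\bar P_i$ is compact, contains $K_i$, and avoids $T_j$ for all
$j\neq i$.

{\bf Step 3: the windows.}
The compact set $L_i=S_i\cap\{|w|=1\}$ lies in $T_i$. So it avoids the closed
set $K\cup\bigcup_{j\neq i}S_j$, and in particular all other $L_j$. Choose
windows $W_i\supset L_i$ with pairwise disjoint closures, such that $\bar W_i$
avoids $K\cup\bigcup_{j\neq i}S_j$. Put
\[
O=M\setminus\bigcup_i\bar W_i.
\]
This is an open neighbourhood of $K$. The family $(P_i,W_i)$ is admissible for
$O$: condition (2) of Definition \ref{admissible} holds because $\bar W_i$ does
not meet $P_i$, while the other $\bar W_j$ stay away from $W_i$. By the choice
of the windows, $S_i\subset G_i$. Proposition \ref{disc} (i) now shows that
every point of $K$ lies in an open subset of $\hat O$ biholomorphic to $\C^N$.

Let $Y\subset\hat O$ be the union of these open subsets. It is connected
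because $K$ is, and Oka by Theorem \ref{criterion}. The set $Y\cap O$ is the
required neighbourhood. The set $K$ is closed in $O$. Its intersection
$K\cap P_i$ with $G_i$ is closed in $G_i$, because $K$ is closed in $M$ and
avoids $W_i$. So $K$ is closed in $\hat O$, and hence in $Y$. The K\"ahler
assertion follows from Proposition \ref{glue}.
\end{pf}

For example, let $M$ be a Kobayashi hyperbolic projective threefold and $K$ a
hyperplane section. Then a whole neighbourhood of $K$ in $M$ is an open subset
of a K\"ahler Oka threefold. More generally, in dimension at least $3$ no
obstruction to the Oka property can be read off from the germ of a manifold
along a proper subvariety.

\begin{remark}
In the proof of Theorem \ref{germ}, the initial coordinates are arbitrary, and
they are changed only by affine maps. So a holomorphic tensor field on $M$
which has constant coefficients in suitable local coordinates can be extended
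to every $G_i$, and hence to $Y$. In particular, if $M$ carries a holomorphic
symplectic form or a holomorphic volume form, then $Y$ can be chosen to carry
one which agrees with it near $K$.
\end{remark}

The idea of gluing copies of affine space into a Hausdorff manifold, and then
applying Theorem \ref{criterion}, is due to Guo, Kusakabe and Wang
(\cite{GKW}). They separate their charts by proper holomorphic maps with values
in auxiliary coordinates. Their gluing can presumably be adapted to embed
non-Stein manifolds too, with a codimension which grows with the dimension.
Here the separation comes from disjoint windows instead. This needs one extra
coordinate in Theorem \ref{main}, and none in Theorem \ref{germ}.

\end{document}
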